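\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{The spherical Bernstein problem with $SO(n-1)$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that, for $n$ large, every embedded minimal $n$-sphere in $S^{n+1}$ which is invariant under $SO(n-1)$ is an equator. This settles Chern's spherical Bernstein problem for a symmetry class of cohomogeneity two. We also show that, in the same dimensions, every closed embedded invariant minimal hypersurface whose orbit space has genus $0$ has an additional rotational symmetry.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed, connected, embedded minimal hypersurface in the unit sphere $S^{n+1} \subset \R^{n+2}$. The simplest examples are the equators and the Clifford hypersurfaces $S^p(\sqrt{p/n}) \times S^{n-p}(\sqrt{(n-p)/n})$.

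Almgren \cite{Almgren} and Calabi \cite{Calabi} proved that a minimal two-sphere in $S^3$ is an equator. The spherical Bernstein problem of Chern \cite{Chern} asks whether embedded minimal $n$-spheres in $S^{n+1}$ are equators for $n \geq 3$ as well. Hsiang \cite{Hsiang} found counterexamples in several dimensions, and Tomter \cite{Tomter} found one in every even-dimensional sphere of dimension at least $4$. All of these are invariant under a large group, which leads to the problem of deciding which symmetries allow a counterexample. The uniqueness results known to us for this problem concern hypersurfaces of cohomogeneity one, which are governed by an ordinary differential equation.

We consider the group $SO(n-1)$, acting on the second factor of $\R^{n+2} = \R^3 \times \R^{n-1}$. The orbit space of an invariant hypersurface is a surface in a three-dimensional hemisphere, so the minimal surface equation remains a partial differential equation. In high dimensions we obtain the following answer.

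\begin{theorem}
\label{thm.1}
There is an integer $n_0$ with the following property. Let $n \geq n_0$, and let $M$ be a closed, simply connected, embedded minimal hypersurface in $S^{n+1}$ which is invariant under $SO(n-1)$. Then $M$ is an equator or the Clifford hypersurface $S^2 \times S^{n-2}$. In particular, if $M$ is homeomorphic to $S^n$, then $M$ is an equator.
\end{theorem}

Some restriction on the dimension is needed, since Hsiang's spheres in $S^4$ are invariant under $O(2) \times O(2)$. Our proof uses a compactness argument, and it gives no explicit value for $n_0$.

The orbit space of a simply connected hypersurface is a disk or a sphere. The method applies to all orbit spaces of genus $0$:

\begin{theorem}
\label{thm.2}
For $n$ sufficiently large, let $M$ be a closed, connected, embedded minimal hypersurface in $S^{n+1}$ which is invariant under $SO(n-1)$, and suppose that its orbit space has genus $0$. Then $M$ is an equator, or $M$ is the Clifford hypersurface $S^2 \times S^{n-2}$, or $M$ is diffeomorphic to $S^1 \times S^{n-1}$ and invariant under a group $O(2) \times O(n-1)$.
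\end{theorem}

The last case includes the Clifford hypersurface $S^1 \times S^{n-1}$. We do not count the solutions of the ordinary differential equation that arises there.

Let us describe the closest earlier work. Minimal hypersurfaces invariant under $SO(n)$ were analyzed by Otsuki \cite{Otsuki}; the closed embedded ones are equators or Clifford hypersurfaces. The recent preprint \cite{preprint} shows that an $O(p) \times O(q)$-invariant embedded minimal hypersphere in $S^{p+q}$ is an equator if $p,q \geq 4$, which confirms a conjecture of Carlotto and Schulz \cite{Carlotto-Schulz}. For $q$ large, the case $p=2$ is contained in Theorem \ref{thm.1}. Ros \cite{Ros} proved that an equator cuts an embedded minimal surface in $S^3$ into two pieces, and Naff and Zhu \cite{Naff-Zhu} studied half-space intersection properties in all dimensions. Brendle \cite{Brendle} combined a two-piece property with the local structure of nodal sets to show that embedded self-shrinkers of genus $0$ are star-shaped. We use his argument in Proposition \ref{star}. The principle that parabolic problems arise from elliptic ones as the dimension tends to infinity appears in Perelman \cite{Perelman} and Davey \cite{Davey}.

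The proof of Theorem \ref{thm.1} runs as follows. Let $D$ be the orbit space of $M$. The two-piece property implies that $D$ is star-shaped with respect to the center of the hemisphere. As $n \to \infty$, the part of $D$ near the center converges, after rescaling, to a mean convex self-shrinker in $\R^3$. At all other points, $D$ is modeled on a mean convex translating soliton. A volume bound shows that this soliton is a plane or a bowl, and both have a spectral gap. It follows that the low invariant eigenvalues of $\Delta+|A|^2$ on $M$ are controlled by the shrinker alone. We deduce that the components of the normal vector in $\R^3$ are second eigenfunctions. By Courant's theorem, the principal curvatures of $D$ cannot vanish. The Poincar\'e--Hopf theorem then rules out the disk, and the maximum principle identifies the sphere with the Clifford hypersurface. Theorem \ref{thm.2} is proved in Section \ref{sec.thm.2} by applying the same spectral estimate to Jacobi fields.

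\section{Star-shapedness}

We first set up the notation. Let $k = n-2 \geq 2$ and $G = SO(k+1)$. We write points of $\R^{n+2}$ as $X = (x,y) \in \R^3 \times \R^{k+1}$, and we put $s = |y|$. Having fixed a unit vector $\omega \in \R^{k+1}$, we identify $S^{n+1}/G$ with the hemisphere
\[S^3_+ = \{(x,s\omega): |x|^2+s^2=1, \ s \geq 0\}.\]

Let $M$ be a closed, connected, embedded, $G$-invariant minimal hypersurface with unit normal $\nu$ and shape operator $A = d\nu$. At each point, $\nu$ is fixed by the isotropy group. Hence $D = M \cap S^3_+$ is a compact connected surface which meets $\{s=0\}$ orthogonally along its (possibly empty) boundary. Moreover,
\[\nu = (\nu',-w \, y),\]
where $w$ is an invariant function which is smooth on $D$. The eigenvalues of $A$ are the principal curvatures $\kappa_1 \geq \kappa_2$ of $D$ in $S^3_+$, together with $-w$, which is counted $k$ times. Let $A_D$ and $H = \kappa_1+\kappa_2$ denote the shape operator and the mean curvature of $D$, and let $Y$ be the gradient of $k \log s$ on $S^3_+$. Then
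\begin{equation}
\label{equation}
H = k w = -\langle Y,\nu \rangle, \qquad |A|^2 = |A_D|^2 + k w^2.
\end{equation}
We identify invariant functions on $M$ with functions on $D$. The volume measure of $M$ then becomes a constant multiple of $s^k$ times the area measure of $D$, and the Laplacian of $M$ becomes $\Delta \varphi = \Delta_D \varphi + \langle Y,\nabla \varphi \rangle$. We recall the standard identities
\[\Delta X = -nX, \qquad \Delta \nu + |A|^2 \nu = 0.\]
The components of $y/s$ are eigenfunctions on $S^k$ with eigenvalue $k$. Therefore, the function $u = ws$ satisfies
\begin{equation}
\label{u}
\Delta u + |A|^2 u = \frac{k}{s^2} \, u
\end{equation}
in the interior of $D$.

We need the two-piece property for open hemispheres, including those whose boundary is tangent to $M$. The following proof combines Frankel's argument with a conformal change of metric, as in \cite{Naff-Zhu}. It does not use the symmetry.

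\begin{proposition}
\label{two.piece}
Suppose that $M$ is not an equator. Let $e \in \R^{n+2}$ be a unit vector, and let $f = \langle e,X \rangle$. Then $M \cap \{f>0\}$ is connected.
\end{proposition}

\textbf{Proof.}
Suppose that $M_1$ and $M_2$ are two different components. Let $g$ be the round metric. The metric $\hat{g} = f^{-2} g$ on $\{f>0\}$ is hyperbolic, and its distance function $\hat{d}$ satisfies
\[\cosh \hat{d}(X_1,X_2) = 1 + \frac{|X_1-X_2|^2}{2 f(X_1) f(X_2)}.\]
Let $X_i \in M_i$. Along a shortest geodesic in $M$ from $X_1$ to $X_2$, the function $f$ has a nonpositive interior minimum. As $M$ is compact and embedded, this gives $f(X_i) \leq C \, |X_1-X_2|^2$ for $i=1,2$. An upper bound for $\hat{d}(X_1,X_2)$ thus gives positive lower bounds, first for $|X_1-X_2|$ and then for $f(X_1)$ and $f(X_2)$. Hence the hyperbolic distance $d$ between $M_1$ and $M_2$ is positive, and it is attained by a geodesic segment.

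The function $V = 1/f$ satisfies $\hat{\nabla}^2 V = V \hat{g}$. Consider the hyperbolic parallel hypersurfaces of $M_i$ near this segment, oriented by the normal that points away from $M_i$. Their mean curvature with respect to $g$ equals $Vh$, where $h = \hat{H} - nV'/V$. Here $\hat{H}$ is the hyperbolic mean curvature, and the prime denotes the derivative along the normal geodesics. Let $\hat{A}^\circ$ be the trace-free part of the hyperbolic second fundamental form $\hat{A}$. From $\hat{H}' = n - |\hat{A}|^2$ and $V''=V$ we obtain
\[h' = -|\hat{A}^\circ|^2 - \Big ( \frac{\hat{H}}{n} + \frac{V'}{V} \Big ) \, h.\]
Since $h=0$ on $M_i$, we have $h \leq 0$. Equality at a positive distance forces the foot point on $M_i$ to be umbilic.

The two parallel hypersurfaces at distance $d/2$ are smooth near the midpoint of the segment. They touch there, and they bound disjoint regions. By the strong maximum principle, they coincide near the midpoint, and $h$ vanishes on them. Thus an open subset of $M_1$ is umbilic, hence totally geodesic. By analyticity, $M$ is an equator, a contradiction. \\

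\begin{lemma}
\label{nodal}
Suppose that $D$ has genus $0$. Let $\varphi \not\equiv 0$ be an invariant solution of $\Delta \varphi + c \varphi = 0$ on $M$, where $c$ is smooth and invariant. If $\varphi$ and $\nabla \varphi$ vanish at an interior point $p$ of $D$, then $\varphi$ has at least three nodal domains in $M$.
\end{lemma}

\textbf{Proof.}
By \cite{Cheng}, the nodal set divides a neighborhood of $p$ in $D$ into at least four sectors, on which the sign of $\varphi$ alternates. Suppose that $\{\varphi>0\}$ and $\{\varphi<0\}$ are connected in $M$. The submanifold $M \cap \{s=0\}$ has codimension $k+1$, so the corresponding subsets of the interior of $D$ are connected as well. We can then find a loop in $\{\varphi>0\} \cup \{p\}$ and a loop in $\{\varphi<0\} \cup \{p\}$ which cross exactly once. This is impossible on a surface of genus $0$. \\

From now on, we call $M$ \emph{admissible} if $D$ has genus $0$ and $M$ is not an equator.

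\begin{proposition}
\label{star}
If $M$ is admissible, then $\nu$ can be chosen so that $w>0$ on all of $D$.
\end{proposition}

\textbf{Proof.}
Suppose that $w(p)=0$ at an interior point. Then $\nu(p) = (e,0)$ for some $e \in \R^3$. The invariant function $f = \langle e,x \rangle$ satisfies $\Delta f + nf = 0$, does not vanish identically, and vanishes at $p$ together with its gradient. It has at least three nodal domains by Lemma \ref{nodal}, which contradicts Proposition \ref{two.piece}. We may therefore assume that $w>0$ in the interior of $D$.

The function $w y_1$ is a component of $-\nu$, so it is positive and superharmonic on $M \cap \{y_1>0\}$. At a point of $\partial D$, the tangent space of $M$ contains $\{0\} \times \R^{k+1}$, and the derivative of $w y_1$ in the direction $y_1$ equals $w$. By the Hopf boundary point lemma, it is positive. \\

We always make this choice of $\nu$. In particular, $H>0$, and $u>0$ in the interior of $D$.

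\section{The key estimate}

In this section we study the quadratic form
\[Q(\varphi) = \int_D (|\nabla \varphi|^2 - |A|^2 \varphi^2) \, s^k\]
when $k$ is large. The natural length scale at a point of $S^3_+$ is $1/v$, where
\[v = \sqrt{k} + |Y| = \sqrt{k} + \frac{k \, |x|}{s}.\]
Writing $\bar{\nabla}$ for the connection of $S^3_+$, we have
\begin{equation}
\label{v}
|\bar{\nabla} v| \leq \frac{k}{s^2}, \qquad |\bar{\nabla} Y| \leq \frac{Ck}{s^2}, \qquad \frac{k}{s^2} \leq v^2 \min \Big \{ 1,\frac{1}{k|x|^2} \Big \}.
\end{equation}
In particular, $1/v$ is $1$-Lipschitz. We also have $|\bar{\nabla}^l Y| \leq C_l \, v^{l+1}$ for all $l$, and (\ref{equation}) gives $H \leq v$ and $kw^2 \leq v^2/k$. All constants are independent of $k$ and $M$.

\begin{lemma}
\label{curvature}
If $M$ is admissible, then $|A_D| \leq Cv$.
\end{lemma}

\textbf{Proof.}
Since $1/v$ vanishes on $\partial D$, the function $|A_D|/v$ attains its maximum at an interior point $p$. Suppose that this maximum tends to infinity along a sequence of admissible hypersurfaces, and rescale $D$ by the factor $|A_D|(p)$. The Lipschitz bound for $1/v$ shows that bounded neighborhoods of $p$ stay away from $\partial D$, and that their curvature is at most $1+o(1)$. The rescaled quantities $Y$, $kw^2$ and $k/s^2$ tend to $0$. By elliptic estimates, a subsequence converges to a complete two-sided immersed minimal surface in $\R^3$ which is not flat. By (\ref{u}) and the Harnack inequality, the functions $u/u(p)$ subconverge to a positive Jacobi field. The limit is therefore stable, so it is a plane by \cite{FCS}. This is a contradiction. \\

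We put
\[\Theta = \frac{\text{\rm vol}(M)}{\text{\rm vol}(S^n)} = \frac{k+1}{2\pi} \int_D s^k.\]

\begin{lemma}
\label{volume}
If $M$ is admissible, then $1 \leq \Theta \leq 8$ and $n \int_D |x|^2 s^k \leq 3 \int_D s^k$.
\end{lemma}

\textbf{Proof.}
The lower bound follows from the monotonicity formula. As in \cite{Hersch}, there is a conformal embedding $\psi: D \to S^2$ with $\int_D \psi \, s^k = 0$. By \cite{Choi-Wang}, the first nonzero eigenvalue of $M$ is at least $n/2$. Hence
\[\frac{n}{2} \int_D s^k \leq \int_D |\nabla \psi|^2 s^k \leq 8\pi,\]
which gives $\Theta \leq 8$. The last assertion follows by integrating the inequality $\Delta |x|^2 \leq 6 - 2n|x|^2$ over $M$. \\

For the rest of this section, we fix a sequence of admissible hypersurfaces with $k \to \infty$. We suppress the index and pass to subsequences when convenient. Let $\xi = \sqrt{k} \, x$. In the coordinates $\xi$, the metric of $S^3_+$, multiplied by $k$, converges on compact sets to the Euclidean metric, and $s^k$ converges to $e^{-|\xi|^2/2}$.

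\begin{proposition}
\label{core}
In the coordinates $\xi$, a subsequence of the surfaces $D$ converges smoothly on compact sets, with multiplicity one, to a surface $\Sigma \subset \R^3$. This surface is a plane through the origin, the sphere of radius $\sqrt{2}$ about the origin, or a cylinder of radius $1$ about a line through the origin. Moreover, $\lim \Theta < 2$.
\end{proposition}

\textbf{Proof.}
Lemmas \ref{curvature} and \ref{volume} give local bounds for curvature and area. So a subsequence converges smoothly, with locally finite multiplicity, to a properly embedded surface $\Sigma$. The second moment bound in Lemma \ref{volume} shows that no weighted area escapes to infinity. In particular, $\Sigma$ is not empty.

Since $\langle x,\nu' \rangle = ws^2$, equation (\ref{equation}) becomes the self-shrinker equation $H = \langle \xi,\nu \rangle$ in the limit. By Proposition \ref{star}, the mean curvature does not change sign on any component of $\Sigma$. Properly embedded shrinkers have polynomial area growth \cite{Ding-Xin}, so Theorem 10.1 in \cite{Colding-Minicozzi} shows that each component is one of the listed surfaces. Any two of these intersect, so $\Sigma$ is connected.

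If the multiplicity were at least two, the normalized distance between two sheets would subconverge to a positive solution of
\[\Delta_\Sigma \varphi - \langle \xi,\nabla \varphi \rangle + |A_\Sigma|^2 \varphi + \varphi = 0\]
on $\Sigma$. Then $\int_\Sigma (|\nabla \zeta|^2 - \zeta^2) \, e^{-|\xi|^2/2} \geq 0$ for all compactly supported $\zeta$, and this fails for a cutoff of the constant function. Thus the multiplicity is one. Finally,
\[\lim \Theta = \frac{1}{2\pi} \int_\Sigma e^{-|\xi|^2/2} \in \Big \{ 1, \, \frac{4}{e}, \, \sqrt{\frac{2\pi}{e}} \Big \}.\]
All three numbers are less than $2$. \\

We fix this subsequence and turn to the part of $D$ that is not seen by $\Sigma$. A translator is a surface in $\R^3$ satisfying $H = -\langle e_z,\nu \rangle$, where $z$ is the height function. The bowl is the rotationally symmetric entire graph with this property.

\begin{proposition}
\label{outer}
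Let $p$ be a sequence of interior points of $D$ with $|\xi(p)| \to \infty$. After rescaling by $v(p)$, a subsequence of the pointed surfaces $(D,p)$ converges smoothly to a translator $\Gamma$, and $s^k/s(p)^k$ converges to $e^z$. Moreover, $\Gamma$ is a vertical plane or a bowl.
\end{proposition}

\textbf{Proof.}
By (\ref{v}), on bounded sets in the rescaled metric we have $v/v(p) \to 1$, and $Y/v(p)$ subconverges to a constant unit vector $e_z$. Using Lemma \ref{curvature}, we obtain in the limit a complete two-sided immersed translator $\Gamma$ with $H \geq 0$. If $H$ vanishes somewhere, then it vanishes identically, and $\Gamma$ is a vertical plane. Otherwise, $\Gamma$ is convex by a theorem of Spruck and Xiao \cite{Spruck-Xiao}, and hence it is a complete graph. By the classification in \cite{HIMW}, it is a bowl, a (possibly tilted) grim reaper cylinder, or a $\Delta$-wing. In the last two cases, $\Gamma$ is a graph over a strip, and its downward translates converge to two parallel planes. To exclude these cases, it suffices to show that
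\begin{equation}
\label{entropy}
\frac{1}{4\pi\tau} \int_\Gamma e^{-\frac{|\,\cdot\,-q|^2}{4\tau}} \leq \lim \Theta
\end{equation}
for all $q \in \R^3$ and $\tau>0$, because $\lim \Theta < 2$.

By the monotonicity formula, all area ratios of the cone over $M$ are at most $\Theta$. So are its Gaussian integrals, with arbitrary center $(x_0,y_0)$ and scale $t$. Let $\mathcal{C} \subset \R^3 \times (0,\infty)$ be the cone over the interior of $D$. Integrating over the orbits gives
\begin{equation}
\label{cone}
\int_{\mathcal{C}} \frac{1}{4\pi t} \, e^{-\frac{|x-x_0|^2}{4t}} \, P(s) \leq \Theta,
\end{equation}
where $P$ is the probability density of $S = |y_0+\sqrt{2t} \, Z|$ and $Z$ is a standard Gaussian vector in $\R^{k+1}$.

Write $p = (\bar{x},\bar{s})$ and $\bar{v} = v(p)$. Note that $\varepsilon := \sqrt{k}/(\bar{v}\bar{s}) \leq 1/|\xi(p)| \to 0$. Given $a \in \R^3$, $b \in \R$ and $\tau>0$, we choose
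\[t = \frac{\tau}{\bar{v}^2}, \qquad x_0 = \bar{x}+\frac{a}{\bar{v}}, \qquad \sigma^2 = \Big ( \bar{s}+\frac{b}{\bar{v}} \Big )^2 - 2tk, \qquad y_0 = \sigma\omega.\]
Here $\sigma>0$ and $\sigma/\bar{s} \to 1$. Split $Z = (Z_1,Z')$, where $Z_1$ is the component along $\omega$. Then
\[S^2 = \Big ( \bar{s}+\frac{b}{\bar{v}} \Big )^2 + 2\sigma\sqrt{2t} \, Z_1 + 2tZ_1^2 + 2t \, (|Z'|^2-k).\]
By Chebyshev's inequality, $\big | |Z'|^2-k \big | \leq \sqrt{k/\varepsilon}$ with probability at least $1-2\varepsilon$. Uniformly for such $Z'$, the function $Z_1 \mapsto \bar{v} \, (S-\bar{s})$ converges in $C^1_{loc}$ to $b+\sqrt{2\tau} \, Z_1$. On compact sets, the density of $\bar{v} \, (S-\bar{s})$ is therefore at least $1-o(1)$ times the Gaussian density with mean $b$ and variance $2\tau$.

The hypersurfaces $\bar{v} \, (\mathcal{C}-p)$ contain pieces which converge smoothly to $\Gamma \times \R \subset \R^4$. Passing to the limit in (\ref{cone}), we find that the Gaussian integral of $\Gamma \times \R$ with center $(a,b)$ and scale $\tau$ is at most $\lim \Theta$. This is equivalent to (\ref{entropy}). \\

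\begin{lemma}
\label{gap}
There is a constant $\delta>0$ such that, if $\Gamma$ is a vertical plane or a bowl, then
\[\int_\Gamma (|\nabla \varphi|^2 - |A_\Gamma|^2 \varphi^2) \, e^z \geq 4\delta \int_\Gamma \varphi^2 \, e^z\]
for every compactly supported function $\varphi$.
\end{lemma}

\textbf{Proof.}
On any translator, $\text{\rm div}(e^z \nabla z) = e^z$ and $|\nabla z| \leq 1$. Integration by parts gives
\[\int_\Gamma |\nabla \varphi|^2 e^z \geq \frac{1}{4} \int_\Gamma \varphi^2 e^z.\]
This settles the case of the plane. On the bowl, $z \sim r^2/2$, $H \sim 1/r$ and $|A_\Gamma| \to 0$ as the distance $r$ from the axis tends to infinity. So the essential spectrum of the quadratic form in question lies in $[\frac{1}{4},\infty)$. The positive function $H$ satisfies $\Delta_\Gamma H + \langle \nabla z,\nabla H \rangle + |A_\Gamma|^2 H = 0$, so the quadratic form equals $\int_\Gamma H^2 \, |\nabla(\varphi/H)|^2 e^z$. If the bottom of its spectrum were $0$, it would be an eigenvalue, and the eigenfunction would be a multiple of $H$. But $\int_\Gamma H^2 e^z = \infty$. \\

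We can now state the key estimate.

\begin{proposition}
\label{key}
There is a number $R_0$ such that the following holds for all sufficiently large $k$ in our sequence. If $\varphi$ is a smooth invariant function on $M$ which vanishes on $\{|\xi| \leq R_0\}$, then
\[Q(\varphi) \geq \delta \int_D v^2 \varphi^2 s^k.\]
\end{proposition}

\textbf{Proof.}
We first prove a local statement. Given $L \geq 1$, we claim that there is a number $R$ such that, for $k$ large,
\begin{equation}
\label{local}
Q(\varphi) \geq 2\delta \int_D v^2 \varphi^2 s^k
\end{equation}
whenever $\varphi$ is supported in a ball $B(q,L/v(q)) \subset S^3_+$ with $s(q)>0$ and $|\xi(q)| \geq R$.

If not, then (\ref{local}) fails along a subsequence with $|\xi(q)| \to \infty$. We may assume that $\varphi$ is supported in one component $U$ of $D \cap B(q,L/v(q))$. Choose $p \in U$. By (\ref{v}), we have $v(p)/v(q) \to 1$ and $|\xi(p)| \to \infty$, so Proposition \ref{outer} applies. The limit $\Gamma$ is properly embedded, and $U$ is connected and has diameter at most $2L+o(1)$ in the rescaled ambient metric. Hence $U$ lies in a piece of $D$ which converges smoothly to a compact part of $\Gamma$. As $kw^2/v^2 \to 0$, Lemma \ref{gap} yields $Q(\varphi) \geq (4\delta-o(1)) \int_D v^2 \varphi^2 s^k$. This contradiction proves the claim.

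By (\ref{v}), if $R_0 \geq R$ is large in terms of $L$, then $v$ varies by at most a factor $2$ on each ball $B(q,4L/v(q))$ with $|\xi(q)| \geq R_0$. A Whitney covering then provides a locally finite family of functions $\eta_i$, supported in balls as in the claim, such that
\[\sum_i \eta_i^2 = 1, \qquad \sum_i |\bar{\nabla} \eta_i|^2 \leq \frac{C v^2}{L^2}\]
on $\{|\xi| \geq R_0, \, s>0\}$. Here $C$ is an absolute constant, and we fix $L$ so that $C/L^2 \leq \delta$. If $\varphi$ vanishes near $\partial D$, the assertion follows from (\ref{local}) and the localization formula
\[Q(\varphi) = \sum_i Q(\eta_i \varphi) - \sum_i \int_D |\nabla \eta_i|^2 \varphi^2 s^k.\]
The general case follows by approximation, since $M \cap \{s=0\}$ has codimension $k+1 \geq 3$ in $M$ and therefore has capacity zero. \\

Let
\[L_\Sigma \varphi = \Delta_\Sigma \varphi - \langle \xi,\nabla \varphi \rangle + |A_\Sigma|^2 \varphi,\]
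which we regard as a self-adjoint operator on $L^2(\Sigma,e^{-|\xi|^2/2})$. On $D$, we normalize $L^2$ norms by using $k \, s^k$ times the area measure. On compact sets, this measure converges to the Gaussian measure on $\Sigma$.

\begin{corollary}
\label{spectral}
Let $\varphi$ be a sequence of invariant functions of norm $1$ satisfying
\[\Delta \varphi + |A|^2 \varphi = -k\mu \, \varphi, \qquad \mu \leq 2.\]
Then, along a subsequence, $\mu$ converges, and $\varphi$ converges smoothly on compact sets to an eigenfunction of $-L_\Sigma$ of norm $1$ with eigenvalue $\lim \mu$. The inner product of two such sequences converges to the inner product of their limits.
\end{corollary}

\textbf{Proof.}
For $R \geq \max\{R_0,1\}$, choose functions $\chi_1,\chi_2$ of $|\xi|$ such that $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $\{|\xi| \leq R\}$, $\chi_1=0$ on $\{|\xi| \geq 2R\}$, and $|\nabla \chi_i|^2 \leq Ck/R^2$. We have $|A_\Sigma|^2 \leq 1$, and $w \to 0$ on compact sets. Hence $|A|^2 \leq 2k$ on the support of $\chi_1$ when $k$ is large. On the support of $\chi_2$, we have $v^2 \geq kR^2$. The localization formula and Proposition \ref{key} give
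\[k\mu \int_D \varphi^2 s^k = Q(\varphi) \geq \delta k R^2 \int_D \chi_2^2 \varphi^2 s^k - (2+C) \, k \int_D \varphi^2 s^k.\]
Thus $\mu$ is bounded from below, and the norm of $\varphi$ on $\{|\xi| \geq 2R\}$ is at most $C/R$ for $k$ large. On compact sets, the operators $\frac{1}{k} (\Delta+|A|^2)$ converge to $L_\Sigma$. The assertion now follows from interior elliptic estimates. \\

The eigenvalues of $-L_\Sigma$, listed with multiplicity, are as follows:
\begin{equation}
\label{table}
\begin{array}{ll}
\text{plane:} & 0, \ 1, \ 1, \ 2, \ \dots \\
\text{sphere:} & -1, \ 0, \ 0, \ 0, \ 2, \ \dots \\
\text{cylinder:} & -1, \ 0, \ 0, \ 0, \ 1, \ 1, \ 1, \ 2, \ \dots
\end{array}
\end{equation}
Indeed, they are $l_1+l_2$ on the plane, $\frac{1}{2} \, l(l+1)-1$ on the sphere, and $m^2+l-1$ on the cylinder, where $l,l_1,l_2 \geq 0$ and $m$ are integers.

\section{Proof of Theorem \ref{thm.1}}

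The spectral information enters through the following statement.

\begin{proposition}
\label{four}
If $n$ is sufficiently large and $M$ is admissible, then the operator $-\Delta-|A|^2$, acting on invariant functions, has exactly one negative eigenvalue. Its kernel consists of the functions $\nu_e = \langle e,\nu' \rangle$ with $e \in \R^3$, and has dimension $3$.
\end{proposition}

\textbf{Proof.}
The functions $\nu_e$ are invariant and lie in the kernel. Suppose that $\nu_e \equiv 0$ for a unit vector $e$. Then the gradient flow of $\langle e,x \rangle$ on $S^{n+1}$ preserves $M$. In stereographic coordinates centered at $(e,0)$, this flow consists of dilations, so $M$ is a cone which is smooth at its vertex. Hence $M$ is an equator, which is excluded. The functions $\nu_e$ thus form a space of dimension $3$. Since $Q(1)<0$, there is also a negative eigenvalue.

If there were five nonpositive eigenvalues along a sequence with $n \to \infty$, Corollary \ref{spectral} would produce five orthonormal eigenfunctions of $-L_\Sigma$ with nonpositive eigenvalues. This contradicts (\ref{table}). \\

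\begin{proposition}
\label{dichotomy}
If $n$ is sufficiently large and $M$ is admissible, then either $D$ is an annulus, or $D$ is a sphere and $\kappa_2>0$ everywhere.
\end{proposition}

\textbf{Proof.}
By Proposition \ref{four}, each $\nu_e$ with $e \neq 0$ is a second eigenfunction in the class of invariant functions. Its nodal domains are invariant because $G$ is connected. Courant's argument therefore applies within this class, and shows that $\nu_e$ has at most two nodal domains.

Let $e_1,e_2$ be principal directions of $D$ for $\kappa_1,\kappa_2$. Suppose that $\kappa_2(p)=0$ at an interior point. Choose $e \in \R^3 \setminus \{0\}$ so that $(e,0)$ is orthogonal to both $\nu(p)$ and $e_1(p)$. Then $\nu_e(p)=0$ and
\[\nabla_i \nu_e(p) = \kappa_i \, \langle (e,0),e_i \rangle = 0, \qquad i=1,2.\]
This contradicts Lemma \ref{nodal}. So $\kappa_2$ has a fixed sign in the interior of $D$.

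At a point of $\partial D$, the shape operator of $M$ equals $-w$ on $\{0\} \times \R^{k+1}$, which contains the conormal of $D$. Hence $\kappa_2=-w<0$ and $\kappa_1=(k+1) \, w$ there, and $e_1$ is tangent to $\partial D$. If $\kappa_2>0$ in the interior, it follows that $\partial D$ is empty, so $D$ is a sphere. Otherwise $\kappa_2<0<\kappa_1$ on all of $D$. In this case, $e_1$ defines a line field without singularities which is tangent to the boundary. The Poincar\'e--Hopf theorem gives $\chi(D)=0$, so $D$ is an annulus. \\

The next result holds for all $k \geq 2$.

\begin{proposition}
\label{convex}
Suppose that $\partial D$ is empty and $\kappa_2>0$ everywhere. Then $M$ is the Clifford hypersurface $S^2 \times S^{n-2}$.
\end{proposition}

\textbf{Proof.}
Write $w_i = \nabla_i w$ and $s_i = \nabla_i s$. Differentiating the last component $-ws$ of $\nu$ along $D$ gives
\begin{equation}
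\label{grad.w}
w_i = -(\kappa_i+w) \, \frac{s_i}{s}.
\end{equation}
Combining (\ref{u}) and (\ref{grad.w}) with $\Delta s = k/s-ns$, we obtain
\[\Delta w = (n-|A|^2) \, w + \frac{2w_1^2}{\kappa_1+w} + \frac{2w_2^2}{\kappa_2+w}.\]
On the set where $\kappa_1>\kappa_2$, the function $\kappa_1$ is a simple eigenvalue of $A$. The Simons identity $\Delta A = (n-|A|^2) \, A$ and the Codazzi equations give
\[\Delta \kappa_1 = (n-|A|^2) \, \kappa_1 + \frac{2 \, (\nabla_2 \kappa_1)^2 + 2 \, (\nabla_1 \kappa_2)^2}{\kappa_1-\kappa_2} + \frac{2k \, w_1^2}{\kappa_1+w}.\]
The last term comes from the $k$ directions tangent to the orbit. Let $r = \kappa_1/w$, so that $\kappa_2 = (k-r) \, w$ and $k/2 \leq r < k$. Where $r>k/2$, we obtain
\begin{align*}
w \, \Delta r &= 2 \, \Big ( \frac{k-r}{\kappa_1+w} + \frac{(k-r)^2}{\kappa_1-\kappa_2} \Big ) \, w_1^2 \\
&\quad + 2 \, \Big ( \frac{r^2}{\kappa_1-\kappa_2} - \frac{r}{\kappa_2+w} \Big ) \, w_2^2 + O(|\nabla r|).
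\end{align*}
Both coefficients are positive, since $r<k$ and
\[\frac{r^2}{\kappa_1-\kappa_2} > \frac{r}{w} > \frac{r}{\kappa_2+w}.\]
If $\max r > k/2$, the strong maximum principle shows that $r$ is constant, and then $\nabla w = 0$. If $r \equiv k/2$, then $D$ is umbilic in $S^3_+$, and again $w = H/k$ is constant. By (\ref{grad.w}), $s$ is constant on $D$. Thus $M$ is a minimal product of round spheres of dimensions $2$ and $n-2$. \\

Now let $M$ be as in Theorem \ref{thm.1}, and suppose that $M$ is not an equator. The orbit map is a retraction of $M$ onto $D$, so $D$ is simply connected. Hence $M$ is admissible, and $D$ is not an annulus. For $n$ large, Propositions \ref{dichotomy} and \ref{convex} show that $M$ is the Clifford hypersurface $S^2 \times S^{n-2}$. This proves Theorem \ref{thm.1}.

\section{Proof of Theorem \ref{thm.2}}

\label{sec.thm.2}

By Propositions \ref{dichotomy} and \ref{convex}, it remains to consider the case that $M$ is admissible and $D$ is an annulus. For $a \in \R^3$, let
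\[J_a = \langle a \times x,\nu' \rangle.\]
This is the normal component of a Killing field which commutes with $G$. Therefore $J_a$ is invariant, and $\Delta J_a + |A|^2 J_a = -nJ_a$.

\begin{proposition}
\label{rotation}
If $n$ is sufficiently large, $M$ is admissible, and $D$ is an annulus, then $J_a \equiv 0$ for some unit vector $a$.
\end{proposition}

\textbf{Proof.}
Suppose that this fails along a sequence with $n \to \infty$, and let $\Sigma$ be the limit from Proposition \ref{core}. Since $D$ is connected and has nonempty boundary, $\Sigma$ is not a sphere. By Proposition \ref{four} and Corollary \ref{spectral}, the operator $-L_\Sigma$ has a negative eigenvalue or at least four nonpositive ones, so (\ref{table}) shows that $\Sigma$ is not a plane. After a rotation, we have $\Sigma = \{\xi_1^2+\xi_2^2=1\}$. The eigenspace of $-L_\Sigma$ for the eigenvalue $1$ is spanned by
\[\xi_1\xi_3, \qquad \xi_2\xi_3, \qquad \xi_3^2-1.\]

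By assumption, the functions $J_a$ form a space of dimension $3$. We apply Corollary \ref{spectral}, with $\mu = n/k$, to an orthonormal basis of this space. The limits form an orthonormal basis of the eigenspace above. Hence there are sequences of unit vectors $a$ and of real numbers $c$ such that $c J_a \to \xi_3^2-1$ on compact sets. We may assume that $a \to a_\infty$. Then $\sqrt{k} \, J_a$ converges to $\langle a_\infty \times \xi,\nu \rangle$. This function is a linear combination of $\xi_1\xi_3$ and $\xi_2\xi_3$, and it is nonzero unless $a_\infty$ is parallel to the $\xi_3$-axis. As $\xi_3^2-1$ is not such a combination, we conclude that $a_\infty = (0,0,\pm 1)$.

Let $F \geq 0$ be a smooth function on $\R^2$ with compact support in $(-1,1) \times \R$, and with $F(0,1)>0$. The function $F(\langle a,\xi \rangle,|\xi|^2)$ is invariant under rotations about $a$. So the vector field
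\[F(\langle a,\xi \rangle,|\xi|^2) \, (a \times x,0)\]
on $S^{n+1}$ is divergence-free. Since $M$ bounds a domain, the divergence theorem gives
\[\int_D F(\langle a,\xi \rangle,|\xi|^2) \, J_a \, s^k = 0.\]
We multiply by $kc$ and pass to the limit. This yields
\[\int_\Sigma F(\pm \xi_3,|\xi|^2) \, (\xi_3^2-1) \, e^{-|\xi|^2/2} = 0.\]
The integrand is nonpositive and does not vanish identically, a contradiction. \\

By Proposition \ref{rotation}, $M$ is invariant under the rotations of $\R^3$ about some axis. The group $SO(2) \times SO(n-1)$ has the same orbits as $O(2) \times O(n-1)$, so $M$ is invariant under the latter. Finally, $M$ is obtained from $D \times S^k$ by collapsing the second factor along $\partial D$. Since $D$ is an annulus, $M$ is diffeomorphic to $S^1 \times S^{n-1}$. This proves Theorem \ref{thm.2}.

\end{document}
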